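\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ps}{\mathcal{M}}
\newcommand{\dom}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}{\overline{\mu}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{\textbf{On abnormal diffusion in the wind-tree model}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hauge and Cohen predicted in the 1960s that the Ehrenfest wind-tree model
with overlapping trees does not diffuse normally. We prove two forms of this
abnormality when the trees are placed at random on a square lattice of
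arbitrary mesh, at every density at which the vacant set percolates. In every
irrational direction, no rescaling of the trajectory converges to Brownian
motion. In almost every direction, the number of returns to the starting
place grows like a positive power of time, and not like a logarithm. Hence
infinite-volume mixing is slower than for a diffusive gas, and a local limit
theorem can only hold on a subdiffusive scale. The predicted law for the
mean square displacement itself remains open.
\end{abstract}

\section{Historical introduction}

A particle in the plane is said to diffuse normally when its mean square
displacement is linear in time, its rescaled path converges to Brownian
motion, and its probability to be back near the starting point at time $t$ is
of order $1/t$. For the periodic Lorentz gas with finite horizon all three
statements are theorems \cite{bs,sv}.

In 1912 P.~and T.~Ehrenfest \cite{ee} proposed a Lorentz gas with flat
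scatterers. A particle of ``wind'' bounces among parallel square ``trees''
placed at random, and so takes only four velocities. More than fifty years
later, Hauge and Cohen \cite{hc} found by kinetic theory that it matters a
great deal whether the trees may overlap. Two overlapping trees form a
concave right angle, which reverses the velocity. A particle that passes near
the vertex of this angle goes back along its own path for a long time. They
concluded that diffusion is abnormal. Simulations agreed \cite{wl}, and van
Beijeren and Hauge \cite{bh} predicted a mean square displacement of order
\begin{equation}\label{vbh}
  t^{\,1-4\rho/3}
\end{equation}
at small dimensionless density $\rho$.

Rigorous work has mostly concerned other regimes. The random model has been
studied in low-density limits \cite{ga,lt}. Periodic tables \cite{hw} have
been treated by Teichm\"uller dynamics, which gives their diffusion exponents
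\cite{dhl} and shows that concave corners lower them \cite{dz}. For aperiodic
tables, recurrence and ergodicity are known generically in the sense of Baire
\cite{tr,mt}. The monograph \cite[\S1.2.4]{dhv} points out how little is known
about the random model, and we know of no published proof that it departs
from normal diffusion at a fixed density.

The question also belongs to infinite ergodic theory. Lenci \cite{le} defined
mixing for extended systems by means of infinite-volume averages, with
aperiodic Lorentz gases in mind, and one of his motives was to be able to
discuss rates of decay of correlations. The return probability is one such
correlation. It also governs the scaling rate in the older definition of Hopf
and Krickeberg \cite{ho,kr}.

\medskip

In this paper the trees are unions of cells of a square lattice, whose mesh
may be arbitrarily small compared to a tree. We show that the second and the
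third property of normal diffusion both fail. The invariance principle fails
under every normalization, and the number of returns up to time $t$ is at
least a power of $t$. There is no assumption of low density. The results hold
on average over the table and, in almost every direction, for almost every
fixed table.

We fall short of (\ref{vbh}) in two respects. We obtain a subdiffusive bound
on the mean square displacement only under a local limit hypothesis, which we
do not prove. Also, our method does not cover Poisson trees in the continuum.

The retracing mechanism is that of Hauge and Cohen. On a lattice it meets the
classical palindromes of Sturmian sequences, and this lets us compute its
probability at every time scale. Each retracing doubles the number of
returns, whence the power law. To see that \emph{typical} orbits behave in
this way, we prove that retracings at distant scales are nearly uncorrelated.
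That part follows the idea of Masur's criterion \cite{ma} and of its analytic
form due to Trevi\~no \cite{tv}. Compactness of the surface is replaced by a
superharmonicity property, which is akin to Forni's variational formulas
\cite{fo}. The use of an energy identity in place of compactness was also
suggested by \cite{oa}.

Sections \ref{sec-model} and \ref{sec-defs} contain the model and the
definitions. The main theorem is stated in Section \ref{sec-thm} and proved in
Section \ref{sec-pf}. Two lemmas are deferred to the Appendix.

\section{Lattice tables and their averages}\label{sec-model}

\subsection{The dynamical system}

A \emph{table} $\omega$ is a set of unit edges of $\Z^2$, called
\emph{walls}. Two unit cells are joined if their common side is not a wall.
The particle moves in the infinite clusters of cells and is reflected by the
walls. Its velocity is $(\sig_1,\sig_2\alpha)$, where
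$\sig\in\{\pm1\}^2$ and $\alpha\in(0,1)$ is irrational. Every irrational
direction is of this form, after exchanging the axes if necessary. We write
$q(t)=(q^{(1)}(t),q^{(2)}(t))$ for the position, and discard the null set of
orbits that meet $\Z^2$.

We observe the particle whenever $q^{(1)}\in\Z$, which happens at unit
intervals of time. Its state is then $x=(s,y)$ with $s=(z,\sigma)$. Here $z$
is the cell in which it is about to travel, and $y\in(0,1)$ is its distance
from the horizontal side of $z$ from which it is receding. The particle lies
on a vertical side of $z$, denoted $e(x)$ or $e(s)$. Let $\ps$ be the set of
these states, and $\mu$ the product of counting measure in $s$ and Lebesgue
measure in $y$.

Define three operations on the pairs $s=(z,\sigma)$. Let
$r(z,\sigma):=(z,-\sigma)$. Let
\[
  a(z,\sigma):=\begin{cases}
  (z+(\sigma_1,0),\sigma), & \text{if no wall separates $z$ from } z+(\sigma_1,0),\\
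  (z,(-\sigma_1,\sigma_2)), & \text{otherwise},\end{cases}
\]
and define $b$ in the same way with the second coordinate. In both cases of
the definition one checks that
\begin{equation}\label{rev}
  a^{-1}=rar,\qquad b^{-1}=rbr,\qquad e(ars)=e(s).
\end{equation}
The billiard map is
\begin{equation}\label{map}
  T(s,y)=\begin{cases}(as,\,y+\alpha), & y+\alpha<1,\\
  (abs,\,y+\alpha-1), & y+\alpha>1.\end{cases}
\end{equation}
It preserves the infinite measure $\mu$.

We call $s=(z,\sigma)$ a \emph{nook} if the two sides of $z$ from which the
particle is receding are both walls. In other words, the particle is leaving a
concave right angle.

\subsection{Assumptions and examples}

The table is drawn from a law $\PP$. We use the following assumptions.
\begin{itemize}
\item[\textbf{(A1)}] $\PP$ is invariant and ergodic under the translations of
  $\Z^2$, and almost surely there is an infinite cluster.
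\item[\textbf{(A2)}] Almost surely some infinite cluster contains a nook.
\item[\textbf{(A3)}] Almost surely the infinite cluster is unique.
\end{itemize}

The main example is the Ehrenfest model on a grid. Fix $N\ge1$ and
$p\in(0,1)$. Each cell is, independently with probability $p$, the lower left
cell of an $N\times N$ tree. Trees may overlap, and all sides of the covered
cells are walls. The three assumptions hold whenever the vacant cells
percolate. For (A2), clear a large box that meets the infinite cluster and
plant in it two trees touching at a corner. Assumption (A3) is given by the
Burton--Keane argument \cite{bk}. A second example is the maze in which each
edge is independently a wall with probability $p\in(0,1/2)$.

\subsection{The infinite-volume average}

Let $\Omega$ be the set of pairs $(\omega,\sigma)$ such that the cell at the
origin lies in an infinite cluster. Give it the probability $P$ under which
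$\omega$ has the conditioned law and $\sigma$ is uniform. After recentering at
the cell of the particle, $a$ and $b$ become bijections of $\Omega$. They
preserve $P$, because they act piecewise by translating $\omega$ and changing
$\sigma$. Thus (\ref{map}) also defines a map $T$ of
\[
  \ps_0:=\Omega\times(0,1),\qquad\text{which preserves } \nu:=P\times\mathrm{Leb}.
\]
A bounded function $f$ on $\ps_0$ gives, for each $\omega$, a function $F$ on
$\ps$, whose value at $x$ is $f$ evaluated on the table seen from $x$. By the
ergodic theorem, for almost every $\omega$,
\begin{equation}\label{iv}
  \avg(F):=\lim_{V\nearrow\ps}\frac1{\mu(V)}\int_V F\,d\mu=\nu(f),
\end{equation}
where $V$ runs over the sets of states in the boxes centered at the origin.
So $F$ is a global observable in the sense of \cite{le}, and $\nu$ represents
the infinite-volume average. The density of nooks is
\[
  \kappa:=P(s\text{ is a nook}),
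\]
which is positive under (A2).

Under (A1)--(A3), the group generated by $a$ and $b$ is ergodic on $\Omega$.
Indeed, it acts transitively on the pairs $(z,\sigma)$ of the infinite
cluster, since both signs can be changed at a nook. An invariant set is
therefore a translation-invariant event for $\omega$.

\section{Definitions and related questions}\label{sec-defs}

The number of returns to the starting edge is
\[
  L_t(x):=\#\{\,0\le n<t \mid e(T^nx)=e(x)\,\}.
\]
Let $\pi$ be a probability law for the initial condition. It will be either
$\nu$ or, on a fixed table, a measure $\mu_g$ with $d\mu_g=g\,d\mu$. We
consider two weak forms of normal diffusion.
\begin{itemize}
\item[\textbf{(N1)}] There are numbers $c_t>0$ such that, under $\pi$, the
  process
  \[ u\mapsto\big(q^{(1)}(tu)-q^{(1)}(0)\big)/c_t \]
  converges in law in $C[0,1]$ to standard Brownian motion, as $t\to\infty$.
\item[\textbf{(N2)}] $\pi(L_t)=t^{o(1)}$, as $t\to\infty$.
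\end{itemize}
Any planar invariance principle with nondegenerate covariance implies (N1),
whatever its normalization. A return probability of order $1/t$ implies (N2),
with $\pi(L_t)$ of order $\log t$.

Let $q_k$ be the denominators of the convergents of $\alpha$, and set
\begin{equation}\label{gamma}
  \Lambda:=\limsup_{k\to\infty}\frac{\log q_k}{k},\qquad
  \gamma:=\frac{\kappa\log2}{24\,\Lambda}.
\end{equation}
The number $\Lambda$ is finite for every quadratic irrational. By L\'evy's
theorem, $(\log q_k)/k\to\pi^2/(12\log2)$ for almost every $\alpha$. For such
$\alpha$ we have $\gamma=\kappa(\log2)^2/(2\pi^2)$.

\section{Abnormal diffusion for lattice tables}\label{sec-thm}

\begin{theorem}\label{main}
Assume {\bf(A1)--(A2)}. For every irrational $\alpha\in(0,1)$:
\begin{itemize}
\item[(a)] {\bf(N1)} fails for $\nu$;
\item[(b)] if $\Lambda<\infty$, then {\bf(N2)} fails for $\nu$, and in fact
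  \[ \liminf_{t\to\infty}\frac{\log\nu(L_t)}{\log t}\ge\gamma. \]
\end{itemize}
Assume also {\bf(A3)}. For almost every $\alpha$ and $\PP$-almost every table:
\begin{itemize}
\item[(c)] for every probability density $g\in L^1(\mu)$, {\bf(N1)} fails for
  $\mu_g$, and
  \[ \limsup_{t\to\infty}\frac{\log\mu_g(L_t)}{\log t}\ge\gamma; \]
\item[(d)] for $\mu$-almost every $x$,
  \[ \limsup_{t\to\infty}\frac{\log L_t(x)}{\log t}\ge\gamma. \]
\end{itemize}
Finally, under {\bf(A1)--(A3)}, polynomially many returns are typical at all
large times:
\begin{itemize}
\item[(e)] $\displaystyle \lim_{\beta\to0^+}\ \liminf_{t\to\infty}\
  \int_0^1\nu\big(L_t\ge t^\beta\big)\,d\alpha=1$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
Assume {\bf(A1)--(A2)} and $\Lambda<\infty$.
\begin{itemize}
\item[(i)] Let $\Delta(n):=\nu(|q(n)-q(0)|^2)$. If the local limit bound
  $\nu(e\circ T^n=e)\le C/\Delta(n)$ holds for all $n\ge 1$, then
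  \[ \liminf_{n\to\infty}\frac{\log\Delta(n)}{\log n}\le1-\gamma. \]
\item[(ii)] Attach independent fair signs $\zeta_e$ to the edges, and set
  $F(x):=\zeta_{e(x)}$. Almost surely $\avg(F)=0$ and
  \[ \sum_{0\le n<t}\avg\big((F\circ T^n)F\big)\ge t^{\gamma-o(1)}. \]
  So global-global mixing cannot take place at the diffusive rate $1/n$.
\item[(iii)] Let $\alpha$ and $\omega$ be as in Theorem \ref{main}(c), and
  let $A\subset\ps$ be the nonempty set of states on one edge. If
  $\rho_n\,\mu(T^{-n}A\cap A)\to\mu(A)^2$, as in Hopf--Krickeberg mixing,
  then $\liminf_n\log\rho_n/\log n\le1-\gamma$.
\end{itemize}
\end{corollary}

\begin{proof}
We have $\nu(L_t)=\sum_{n<t}\nu(e\circ T^n=e)$. If the conclusion of (i)
failed, this sum would be $O(t^{\gamma-\eps})$ for some $\eps>0$, against (b).
The same argument, with (c) and $g=1_A/\mu(A)$, gives (iii). For (ii), apply
(\ref{iv}) to the table together with its signs. This gives
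$\avg((F\circ T^n)F)=\nu(e\circ T^n=e)$.
\end{proof}

\begin{remark}
Assumption (A2) fails for separated square trees, for which Hauge and Cohen
predicted normal diffusion. The exponent $\gamma$ is surely not optimal. At
low density $\kappa$ is quadratic in the density, whereas the correction in
(\ref{vbh}) is linear.
\end{remark}

\begin{remark}
Our assumptions allow periodic tables, whose orbits need not spread evenly
over the region that they cross. An unconditional version of Corollary
\ref{cor}(i) would presumably have to use the independence of the trees.
\end{remark}

\section{Proof of Theorem \ref{main}}\label{sec-pf}

The proof has four stages.

\smallskip
\emph{Stage 1:} We compute the probability of retracing and prove (a)--(b).

\emph{Stage 2:} We establish an inequality for averages over the direction.

\emph{Stage 3:} We deduce the statements (c)--(d) on a fixed table.

\emph{Stage 4:} We show that distant scales decorrelate and prove (e).
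\smallskip

We write $\|\cdot\|_{\Z}$ for the distance to the nearest integer, and
$\|\cdot\|$ and $\ip{\cdot}{\cdot}$ for the $L^2$ norm and product. All
functions are real.

\subsection{Stage 1: Retracing}

For $0<\delta<1$, let $G(\delta):=\{(s,y)\mid s\text{ is a nook},\ y<\delta\}$,
so that $\nu(G(\delta))=\kappa\delta$.

\begin{lemma}\label{retrace}
Let $Q\ge2$, and suppose that $\|n\alpha\|_{\Z}\ge\delta$ for $0<n<Q$. Then
the sets $T^{-n}G(\delta)$, $0\le n<Q$, are disjoint. Moreover, for
$x\in G(\delta)$,
\[ e(T^{-n}x)=e(T^nx),\qquad 0\le n<Q. \]
\end{lemma}

\begin{proof}
Two visits to $G(\delta)$ that are $n$ steps apart force
$\|n\alpha\|_{\Z}<\delta$. This proves the first claim.

Let $x=(s_0,y)\in G(\delta)$, and let $s_n$ be the first component of $T^nx$.
By (\ref{map}),
\[
  s_n=a\,b^{\,i_n}s_{n-1},\qquad
  i_n:=\lfloor y+n\alpha\rfloor-\lfloor y+(n-1)\alpha\rfloor.
\]
Since $y<\delta$, we have $\lfloor y+n\alpha\rfloor=\lfloor n\alpha\rfloor$
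for $|n|<Q$. Also $\lfloor-n\alpha\rfloor=-1-\lfloor n\alpha\rfloor$ for
$n\ne0$. Hence $i_0=1$, $i_1=0$, and $i_{1-n}=i_n$ for $2\le n<Q$.

We claim that $s_{-n}=ars_n$ for $1\le n<Q$. Because $s_0$ is a nook,
$s_{-1}=b^{-1}a^{-1}s_0=rs_0$. By (\ref{rev}), $ars_1=aras_0=rs_0$ as well. If
the claim holds for $n-1\ge1$, then
\[
  s_{-n}=b^{-i_n}a^{-1}s_{1-n}=b^{-i_n}rs_{n-1}=r\,b^{\,i_n}s_{n-1}
  =ra^{-1}s_n=ars_n.
\]
The last identity in (\ref{rev}) completes the proof.
\end{proof}

Suppose that $T^nx\in G(\delta)$ for some $n<Q$. By the lemma, each return at
a time $0\le j<n$ has a mirror image at time $2n-j$. Therefore
\begin{equation}\label{double}
  L_{2n+1}(x)\ge2L_n(x).
\end{equation}

For $k\ge2$, put $\delta_k:=\|q_{k-1}\alpha\|_{\Z}$. We use three standard
facts \cite{kh}:
\[
  \|n\alpha\|_{\Z}\ge\delta_k\ \text{ for }0<n<q_k,\qquad
  q_k\delta_k>\tfrac12,\qquad q_{k}\ge2q_{k-2}.
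\]
Define the event of retracing at scale $k$ by
\[
  B_k:=\bigcup_{q_k/2\le n<q_k}T^{-n}G(\delta_k).
\]
The union is disjoint and has at least $q_k/3$ terms. So
\begin{equation}\label{share}
  \nu(B_k)\ge\kappa/6,\qquad \nu(B_k\,\triangle\,T^{-1}B_k)\le2\delta_k.
\end{equation}

\emph{Proof of (a).} The function $q^{(1)}$ is linear between integer times,
and $q^{(1)}(n)$ is the abscissa of $e(T^nx)$. Take $t=2q_k$. On $B_k$, the
rescaled path in (N1) belongs to
\[
  \mathcal{R}:=\big\{w\in C[0,1]\ \big|\ \exists\,c\in[\tfrac14,\tfrac12]:\
  w(c+u)=w(c-u)\ \ \forall u\in[0,\tfrac14]\big\},
\]
whatever the value of $c_t$. This set is closed and has Wiener measure zero
(Lemma \ref{bm}). By the portmanteau theorem,
\begin{equation}\label{n1}
  \text{(N1) for }\pi\quad\Longrightarrow\quad\pi(B_k)\to0.
\end{equation}
For $\pi=\nu$ this contradicts (\ref{share}).

\emph{Proof of (b).} Let $M_J:=\sum_{j=1}^J1_{B_{4j}}$. Since
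$q_k/2\ge2q_{k-4}$, inequality (\ref{double}) gives
$L_{2q_k}\ge2L_{2q_{k-4}}$ on $B_k$. Hence
\begin{equation}\label{LM}
  L_{2q_{4J}}\ge2^{M_J},\qquad \nu(M_J)\ge\kappa J/6.
\end{equation}
By Jensen's inequality, $\nu(L_{2q_{4J}})\ge2^{\kappa J/6}$. The largest $J$
with $2q_{4J}\le t$ is at least $(1-o(1))\log t/(4\Lambda)$. This proves (b).

\subsection{Stage 2: Averaging over the direction}

From now on we assume (A1)--(A3). Let $\Xi:=\Omega\times[0,1)^2$, with the
probability $\lambda:=P\times\mathrm{Leb}$. Glue the right side of the square
$s$ to the left side of the square $as$, and its top to the bottom of the
square $bs$. For each table this is the usual unfolded surface. It covers the
torus, with branching only over the origin and cone angles at most $6\pi$.

The straight-line flow in any direction preserves $\lambda$. The flow $\Phi^t$
with velocity $(1,\alpha)$ is the suspension of $T$ with roof $1$, over the
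section $y_1=0$. We regard a function on $\ps_0$ as a function on $\Xi$ by
keeping it constant along $\Phi^t$, $0\le t<1$. Note that $\Xi$ does not
depend on $\alpha$.

Let $\dom$ be the space of bounded measurable functions on $\Xi$ that are
Lipschitz on each surface, with a uniform constant. For $u,v\in\dom$,
\begin{equation}\label{stokes}
  \ip{\partial_1u}{\partial_2v}=\ip{\partial_2u}{\partial_1v}.
\end{equation}
Indeed, the difference of the two sides is the mean of $\oint u\,dv$ around a
square. The contributions of opposite sides cancel, because $a$ and $b$
preserve $P$.

For $\tau=\alpha+\imath\eta$ in the upper half-plane, set
\[
  X:=\eta^{-1/2}(\partial_1+\alpha\partial_2),\qquad Y:=\eta^{1/2}\partial_2,
  \qquad E_\tau(u):=\|Xu\|^2+\|Yu\|^2.
\]
For $\varphi\in L^2(\lambda)$ and $m>0$, define
\[
  W_m(\varphi;\tau):=\sup_{u\in\dom\setminus0}\
  \frac{\ip{\varphi}{u}^2}{m^{-1}E_\tau(u)+\|u\|^2}\ \le\|\varphi\|^2.
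\]

\begin{lemma}\label{super}
For $0<\eta\le1/2$,
\[ \int_0^1W_m(\varphi;\alpha+\imath\eta)\,d\alpha\le4\pi\,W_m(\varphi;\imath). \]
If $\lambda(\varphi)=0$, then $W_m(\varphi;\imath)\to0$ as $m\to0$.
\end{lemma}

\begin{proof}
The norms $(E_\tau+\|\cdot\|^2)^{1/2}$ are equivalent and separable. By
monotone convergence, it is enough to prove the inequality with $\dom$
replaced by a finite-dimensional subspace. There
$W_m=m\ip{\varphi}{R\varphi}$, where $R:=(E_\tau+m)^{-1}$ and forms are
identified with operators. We show that this function of $\tau$ is
superharmonic.

Consider the symmetric forms
\[
  H_1(u,v):=\ip{Xu}{Xv}-\ip{Yu}{Yv},\qquad H_2(u,v):=\ip{Xu}{Yv}+\ip{Yu}{Xv}.
\]
Direct differentiation gives $\eta\partial_\eta E_\tau=-H_1$,
$\eta\partial_\alpha E_\tau=H_2$, and
$\eta^2(\partial_\alpha^2+\partial_\eta^2)E_\tau=2E_\tau$. With $u:=R\varphi$
and $v_j:=RH_ju$, we obtain
\[
  \eta^2(\partial_\alpha^2+\partial_\eta^2)\ip{\varphi}{R\varphi}=2S-2E_\tau(u),
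  \qquad S:=H_1(u,v_1)+H_2(u,v_2).
\]
By the definition of $v_j$, we have $S\ge E_\tau(v_1)+E_\tau(v_2)$. On the
other hand,
\[
  S=\ip{Xu}{Xv_1+Yv_2}+\ip{Yu}{Xv_2-Yv_1},
\]
and (\ref{stokes}) shows that
\[
  \|Xv_1+Yv_2\|^2+\|Xv_2-Yv_1\|^2=E_\tau(v_1)+E_\tau(v_2).
\]
The Cauchy--Schwarz inequality gives $S^2\le E_\tau(u)\,S$, so
$S\le E_\tau(u)$.

Thus $W_m$ is bounded and superharmonic. Its value at $\imath$ is at least its
Poisson integral over the line $\mathrm{Im}\,\tau=\eta$. The Poisson kernel is
at least $1/(4\pi)$ for $0<\alpha<1$, which proves the inequality.

Suppose that the last assertion fails. Then there are $u_n\in\dom$ with
$\|u_n\|\le1$, $E_\imath(u_n)\to0$, and $|\ip{\varphi}{u_n}|\ge c>0$. A weak
limit point of $(u_n)$ is invariant under the horizontal and the vertical
flow. It is therefore a function on $\Omega$ invariant under $a$ and $b$, and
so a constant. This contradicts $\lambda(\varphi)=0$.
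\end{proof}

To apply the lemma, we must turn almost invariant functions into test
functions of small energy. For $0<\eps<1$ and an integer $l\ge2$, call the
pair $(\alpha,l)$ \emph{$\eps$-good} if
\[ \|n\alpha\|_{\Z}\ge\eps2^{-l}\qquad\text{for }0<n\le2^{l+3}. \]
For each $l$, the set of $\alpha\in(0,1)$ that are not good has measure at
most $16\eps$.

Let $\G_l$ be the $\sigma$-algebra on $\ps_0$ generated by $s$ and by the arcs
into which the points $n\alpha$, $|n|\le2^l$, cut the circle. These
$\sigma$-algebras increase to the full one. For a function $f$ on $\ps_0$ with
$|f|\le1$, put $f_l:=\nu(f\,|\,\G_l)$ and
\begin{equation}\label{theta}
  \theta_l(f):=\|f_{l+1}-f_{l-1}\|^2+\max_{|n|\le2^l}\|f\circ T^n-f\|^2+2^{-l}.
\end{equation}

\begin{lemma}\label{approx}
Let $(\alpha,l)$ be $\eps$-good and $\tau_l:=\alpha+\imath4^{-l}$. There is
$u\in\dom$ with $|u|\le1$ such that
\[
  E_{\tau_l}(u)\le C_\eps\,\theta_l(f),\qquad \|u-f_l\|\le h_\eps(\theta_l(f)).
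\]
The constant $C_\eps$ and the bounded function $h_\eps$ depend only on $\eps$,
and $h_\eps(\theta)\to0$ as $\theta\to0$.
\end{lemma}

The proof is in Section \ref{app-approx} of the Appendix.

\subsection{Stage 3: A fixed table}

We first show that $(\ps_0,\nu,T)$ is ergodic for almost every $\alpha$. Fix
$\varphi$ on $\Xi$ with $|\varphi|\le1$ and $\lambda(\varphi)=0$. Let
$f=f^\alpha$ be its conditional expectation on the $\Phi$-invariant sets. This
is a $T$-invariant function on $\ps_0$, and $\ip{\varphi}{f}=\|f\|^2$. As
$l\to\infty$, we have $f_l\to f$ in $L^2$ and $\theta_l(f)\to0$. Using the
functions of Lemma \ref{approx} in the definition of $W_m$, we get
\[
  1_{\{(\alpha,l)\ \eps\text{-good}\}}\,
  \big(\|f^\alpha\|^2-W_m(\varphi;\tau_l)\big)^+\longrightarrow0
\]
for every irrational $\alpha$. Dominated convergence and Lemma \ref{super}
give
\[
  \int_0^1\|f^\alpha\|^2\,d\alpha\le4\pi\,W_m(\varphi;\imath)+16\eps.
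\]
Let $m$ and $\eps$ tend to $0$. Then $f^\alpha=0$ for almost every $\alpha$.
Ergodicity follows by taking countably many $\varphi$ whose span is dense in
the functions of mean zero. Fix an ergodic $\alpha$ with $\Lambda<\infty$.

\emph{Proof of (c).} The functions $w_k:=1_{B_k}/\nu(B_k)$ are bounded by
$6/\kappa$ and have mean $1$. By (\ref{share}), $\|w_k\circ T-w_k\|\to0$. Every
weak limit point is invariant, so $w_k\to1$ weakly.

By Mazur's lemma, there are convex combinations $\bar w_n$ of
$\{w_k\}_{k\ge n}$ that converge to $1$ in norm, and along a subsequence
$\nu$-almost everywhere. By translation invariance, for almost every table
this convergence holds $\mu$-almost everywhere on $\ps$. On such a table,
$\mu_g(\bar w_n)\to1$ along the subsequence for every probability density $g$.
Hence $\limsup_k\mu_g(B_k)\ge\kappa/6$, and (N1) fails by (\ref{n1}).

The same argument applies to $M_J/\nu(M_J)$, and gives
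$\limsup_J\mu_g(M_J)/J\ge\kappa/6$. Jensen's inequality and (\ref{LM}) then
give the bound on $\mu_g(L_t)$.

\emph{Proof of (d).} Since $\sum_k\delta_k<\infty$, the Borel--Cantelli lemma
and (\ref{share}) show that $\limsup_JM_J/J$ is invariant. It is therefore
almost everywhere constant. By Fatou's lemma for bounded sequences, this
constant is at least $\kappa/6$. Now (\ref{LM}) gives the assertion
$\nu$-almost everywhere, and translation invariance gives it
$\mu$-almost everywhere on almost every table.

\subsection{Stage 4: Decorrelation of distant scales}

Lemma \ref{super} requires a function $\varphi$ that does not depend on
$\alpha$. We therefore describe retracing by means of a small square next to
each nook.

Fix $\eps\in(0,1/100)$. For $j\ge1$ let $r_j:=\eps2^{-j}$, and define on $\Xi$
\[
  \varphi_j(s,y_1,y_2):=4r_j^{-2}\ 1_{\{s\text{ is a nook}\}}\
  1_{[0,r_j/2]}(y_1)\ 1_{[r_j/2,r_j]}(y_2).
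\]
Then $\lambda(\varphi_j)=\kappa$. The squares that support $\varphi_j$ and
$\varphi_{j+1}$ both lie in $[0,r_j/2]\times[r_j/4,r_j]$. These rectangles are
similar to each other and have bounded overlap. The Poincar\'e inequality for
a difference of averages is scale invariant in the plane, so
$\sum_j\ip{\varphi_{j+1}-\varphi_j}{u}^2\le CE_\imath(u)$. Consequently
$\ip{\varphi_j-\varphi_1}{u}^2\le Cj\,E_\imath(u)$, and
\begin{equation}\label{logcap}
  W_m(\varphi_j-\kappa;\imath)\le Cmj+2W_m(\varphi_1-\kappa;\imath).
\end{equation}

On $\ps_0$, let $\psi_j:=\int_0^1\varphi_j\circ\Phi^t\,dt$. This is the
indicator of the nooks times a function of $y$ of total variation at most
$4/r_j$. Also $\nu(\psi_j)=\kappa$ and $0\le\psi_j\le(2/r_j)1_{G(r_j)}$. For
$j\ge2$, set
\[
  \chi_j:=2^{1-j}\sum_{2^{j-1}\le n<2^j}\psi_j\circ T^n
  \quad\text{if $(\alpha,j)$ is $\eps$-good},
\]
and $\chi_j:=0$ otherwise. In the good case $\nu(\chi_j)=\kappa$, and the
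summands have disjoint supports by Lemma \ref{retrace}. In all cases, using
also (\ref{double}), we have
\begin{gather}
  0\le\chi_j\le4/\eps,\qquad
  \|\chi_j\circ T^n-\chi_j\|^2\le C_\eps|n|\,2^{-j},\label{chi1}\\
  \chi_j(x)>0\quad\Longrightarrow\quad L_{2^{j+1}}(x)\ge2L_{2^{j-1}}(x).\label{chi2}
\end{gather}

\begin{lemma}\label{decor}
$\displaystyle\lim_{A\to\infty}\ \sup_{j\ge2,\ j'\ge Aj}\
\int_0^1\big|\mathrm{Cov}_\nu(\chi_j,\chi_{j'})\big|\,d\alpha=0$.
\end{lemma}

\begin{proof}
Let $f:=\eps\chi_{j'}/4$ and $K:=\lfloor j'/4\rfloor$. As $A\to\infty$, we have
$K\to\infty$ and $j/K\to0$. By (\ref{chi1}) and the orthogonality of
martingale increments,
\begin{equation}\label{sumtheta}
  \sum_{K<l\le2K}\theta_l(f)\le C_\eps.
\end{equation}
Choose $\alpha\in(0,1)$ and $l\in(K,2K]$ uniformly and independently. Fix
$\eps'\in(0,1)$. The pair $(\alpha,l)$ fails to be $\eps'$-good with
probability at most $16\eps'$.

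Let $d_l$ be the length of the longest arc of $\G_l$. The first $q_k$ points
of the rotation leave gaps of length at most $2/q_k$. By L\'evy's theorem,
$d_l\le2^{-l/2}$ for almost every $\alpha$ and all large $l$. So this bound
fails with probability $o(1)$.

Suppose that neither failure occurs, and that $(\alpha,j)$ is $\eps$-good,
since otherwise the covariance is zero. Take $u$ from Lemma \ref{approx},
applied with $\eps'$. Then
\begin{align*}
  \mathrm{Cov}_\nu(\chi_j,f)={}&\ip{\chi_j}{f-f_l}+\ip{\chi_j-\kappa}{f_l-u}\\
  &+\ip{\chi_j-\varphi_j}{u}+\ip{\varphi_j-\kappa}{u}.
\end{align*}
We show that the mean absolute value of each term, over $(\alpha,l)$, tends to
zero.

For $0\le n<2^j$, the first component of $T^nx$ is $\G_l$-measurable. By the
bound on the variation of $\psi_j$, the $L^1$ distance of $\chi_j$ from
$\nu(\chi_j\,|\,\G_l)$ is at most $4d_l/r_j$. So the first term is at most
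$C_\eps2^{j-K/2}$.

The second term is at most $(4/\eps)h_{\eps'}(\theta_l(f))$. Its mean tends to
zero by (\ref{sumtheta}).

The measure $\chi_j\lambda$ is obtained from $\varphi_j\lambda$ by moving mass
along the flow for times of absolute value at most $2^j$. So the third term is
at most
\[
  2^{j+1}\|\varphi_j\|\,\|(\partial_1+\alpha\partial_2)u\|
  \le C_\eps4^j\,2^{-l}E_{\tau_l}(u)^{1/2}\le C_{\eps,\eps'}2^{2j-K}.
\]

The square of the fourth term is at most
$W_{1/K}(\varphi_j-\kappa;\tau_l)\,\big(C_{\eps'}K\theta_l(f)+1\big)$. By
(\ref{sumtheta}), the second factor has bounded mean. By Lemma \ref{super} and
(\ref{logcap}), the mean of the first factor is at most
\[
  C\,j/K+8\pi\,W_{1/K}(\varphi_1-\kappa;\imath)\longrightarrow0.
\]
The Cauchy--Schwarz inequality completes the estimate.

On the exceptional pairs we use $|\mathrm{Cov}_\nu(\chi_j,f)|\le2$. Since
$\eps'$ is arbitrary, the lemma follows.
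\end{proof}

\emph{Proof of (e).} Let $I$ and $A$ be large integers. Given $t$, put
$K_I:=\lfloor\frac13\log_2t\rfloor$ and $K_i:=\lfloor K_{i+1}/(2A)\rfloor$ for
$1\le i<I$. For large $t$ we have $K_1\ge c\log t$, with $c=c(I,A)>0$. Define
\[
  Z:=\frac1I\sum_{i=1}^I\frac1{K_i}\sum_{K_i<j\le2K_i}\chi_j.
\]
Pairs of scales from the same window contribute at most $16/(\eps^2I)$ to the
variance of $Z$. Pairs from different windows have ratio at least $A$. By
Lemma \ref{decor}, we can fix $I$ and $A$ so that, for all large $t$,
\[ \int_0^1\mathrm{Var}_\nu(Z)\,d\alpha\le\eps\kappa^2/16. \]

The ratio $\nu(Z)/\kappa$ is a weighted proportion of good scales. By Markov's
inequality, it is at least $1/2$ outside a set of $\alpha$ of measure at most
$32\eps$. By Chebyshev's inequality, $Z\ge\kappa/4$ with probability at least
$1-33\eps$ in $(\alpha,x)$.

On this event, since $\chi_j\le4/\eps$, some window contains at least
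$\kappa\eps K_1/16$ scales with $\chi_j>0$. At least half of them have the
same parity. Applying (\ref{chi2}) to these, and noting that
$2^{2K_I+1}\le t$, we get
\[ L_t\ge2^{\kappa\eps K_1/32}\ge t^\beta, \]
with $\beta>0$ independent of $t$. As $\eps$ is arbitrary, this proves (e) and
Theorem \ref{main}. \qed

\appendix
\section{Appendix}

\subsection{Brownian paths are not retraced}

\begin{lemma}\label{bm}
The set $\mathcal{R}$ is closed in $C[0,1]$ and has Wiener measure zero.
\end{lemma}

\begin{proof}
It is closed because the center $c$ ranges over a compact interval. Almost
surely, a Brownian path has a local maximum in every open interval, and has
different maxima on any two disjoint closed intervals with rational endpoints
\cite[Ch.~2]{mp}. If such a path belonged to $\mathcal{R}$, a local maximum at
$c+u$, with $0<u<1/4$, would give a local maximum of the same height at $c-u$.
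This is impossible.
\end{proof}

\subsection{Proof of Lemma \ref{approx}}\label{app-approx}

Write $Q:=2^l$, $g:=f_l$, and $\theta:=\theta_l(f)$. Here
$X=Q(\partial_1+\alpha\partial_2)$ and $Y=Q^{-1}\partial_2$. Constants depend
only on $\eps$.

\emph{Displacements along the flow.} For $|n|\le Q/2$, the $\sigma$-algebra
$T^{-n}\G_l$ is generated by $s$ and the cut points $(k-n)\alpha$, $|k|\le Q$.
Indeed, these include all the discontinuities of $T^n$. So
$\G_{l-1}\subset T^{-n}\G_l\subset\G_{l+1}$. Since
$g\circ T^n=\nu(f\circ T^n\,|\,T^{-n}\G_l)$, it follows that
\[
  \|g\circ T^n-g\|\le\|f\circ T^n-f\|+2\|f_{l+1}-f_{l-1}\|.
\]
By the triangle inequality, for all $n$,
\begin{equation}\label{along}
  \|g\circ T^n-g\|^2\le C(1+|n|/Q)^2\,\theta.
\end{equation}

\emph{Displacements across the flow.} Let $0<h<\eps/Q$ and $y+h<1$. If
$g(s,y+h)\ne g(s,y)$, then $[y,y+h]$ contains a point $n\alpha$ with
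$0<|n|\le Q$. By goodness it contains no other point $k\alpha$ with
$|k|\le4Q$. If $n>0$, it contains none with $-3Q\le k\le0$. Then
$g\circ T^{2Q}$ takes the same value at $(s,y)$ and at $(s,y+h)$. If $n<0$, the
same holds for $g\circ T^{-2Q}$. By (\ref{along}),
\begin{equation}\label{across}
  \int_{y+h<1}|g(s,y+h)-g(s,y)|^2\,d\nu\le C\theta.
\end{equation}

On $\Xi$, a vertical displacement by $h$ changes the last crossing of the
section from $(s,y)$ to $(s,y+h)$, outside a set of measure $h\le\theta$. Thus
(\ref{along}), (\ref{across}) and the triangle inequality give
\begin{equation}\label{both}
  \|g\circ e^{tX}-g\|^2+\|g\circ e^{tY}-g\|^2\le C(1+|t|)^2\,\theta,
\end{equation}
where $e^{tX}$ and $e^{tY}$ are the flows of $X$ and $Y$ on $\Xi$.

\emph{Interpolation.} Measure lengths in the plane so that $X,Y$ is an
orthonormal frame. This does not change areas. The lattice vector $(n,k)$ has
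coordinates $(n/Q,\,Q(k-n\alpha))$. By goodness, every nonzero vector of
$\Z^2$ has length at least $\eps$. So $\Z^2$ has a basis of vectors of length
at most $C$. Cutting the parallelograms of this basis along a diagonal gives a
periodic triangulation with vertex set $\Z^2$. Its triangles have area $1/2$
and diameter at most $C$. It lifts to all the unfolded surfaces.

Two adjacent triangles form a parallelogram $D$. This is a fundamental domain
of $\Z^2$ with no lattice point in its interior. Along a lift of $D$, the sheet
over any point is obtained from the sheet over a base point by a word in
$a^{\pm1},b^{\pm1}$ that does not depend on the table. Lifting therefore
identifies $(\Omega\times D,\,P\times\mathrm{Leb})$ with $(\Xi,\lambda)$. Below,
``mean'' refers to $P$.

Consider a square in $D$ with sides along $X$ and $Y$. Any two of its points
are joined inside it by an $X$-segment and a $Y$-segment. By (\ref{both}), the
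integral over the square of the squared deviation of $g$ from its average has
mean at most $C\theta$. For small $\rho>0$, let $D_\rho$ be the set of points
of $D$ at distance at least $\rho$ from $\partial D$. It is covered by a
connected chain of such squares, whose number is bounded above and whose
overlaps are bounded below in terms of $\rho$ and $\eps$. So the variance of
$g$ on $D_\rho$ has mean at most $C_\rho\theta$.

For a lifted triangle $\Delta$, let $g_\Delta$ be the average of $g$ over the
copy of $\Delta$ shrunk by a factor $3$ about its centroid. These copies lie
in $D_{\rho_0}$, for some $\rho_0=\rho_0(\eps)$. For adjacent triangles
$\Delta,\Delta'$ and all $\rho\le\rho_0$, using $|g|\le1$, we obtain
\begin{equation}\label{tri}
  P\big(|g_\Delta-g_{\Delta'}|^2\big)\le C\theta,\qquad
  P\Big(\int_\Delta|g-g_\Delta|^2\Big)\le C_\rho\theta+C\rho.
\end{equation}

At most $18$ corners of triangles meet at a vertex of the surface. Define $u$
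at each vertex as the average of the corresponding values $g_\Delta$, and
extend it affinely to each triangle. Then $u\in\dom$ and $|u|\le1$. At each
vertex of $\Delta$, the difference $u-g_\Delta$ is bounded by a sum of at most
$18$ differences between adjacent triangles. Since the triangles have bounded
shape, (\ref{tri}) gives
\[
  E_{\tau_l}(u)\le C\theta,\qquad
  \|u-g\|^2\le\inf_{0<\rho\le\rho_0}\,(C_\rho\theta+C\rho).
\]
The last quantity tends to zero with $\theta$. \qed

\end{document}
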